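# Fourier interpolation without a frequency gap: nearly proper recovery, high accuracy, and every fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We recover a sum of $k$ exponentials with arbitrary real frequencies from samples on a bounded window, under adversarial $L^2$ noise. In every fixed dimension, we give an algorithm with $k\cdot\mathrm{polylog}$ samples and time, noise amplification $1+\varepsilon$, and polylogarithmic dependence on the accuracy $\delta$. In dimension one, we convert its output in polynomial time into a sum of $O(k\log^9(k/\delta))$ exponentials with real frequencies, accurate on the whole window. Earlier polynomial-time algorithms achieved nearly linear output sparsity only on a smaller window.

## 1. Introduction

Let $\|\cdot\|$ be the norm of $L^2([0,1]^d)$, and let
$$\mathcal E(k,F)=\Big\{\sum_{j=1}^k c_je^{i\omega_j\cdot t}:\ c_j\in\mathbb C,\ \omega_j\in[-F,F]^d\Big\}.$$
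The frequencies need not be separated, and the coefficients are unrestricted.

In the *Fourier interpolation problem* of Chen, Kane, Price and Song [CKPS], we may evaluate $x=f+g$ at points of $[0,1]^d$, where $f\in\mathcal E(k,F)$ and $g\in L^2$ is fixed but arbitrary. We must output $y$ with
$$\|y-f\|\le c\|g\|+\delta\|f\|. \tag{1}$$
In the original formulation, $y$ is itself a sum of few exponentials. We call an algorithm *nearly proper* if it outputs $\tilde O(k)$ of them, where $\tilde O$ hides powers of $\log(kF/\delta)$.

### Previous results

The following results are for $d=1$. "Polylog" means that the cost is polylogarithmic in $1/\delta$.

| Source | Samples | Time | Output | Accuracy $\delta$ |
|---|---|---|---|---|
| [CKPS] | $\tilde O(k^{51})$ | polynomial | $\tilde O(k^{10})$ exponentials | polylog |
| Song, Sun, Weinstein, Zhang [SSWZ] | $\tilde O(k^4)$ | polynomial | $\tilde O(k^4)$ exponentials | polylog |
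| Cai, Chen, Shao, Wang [C1], with Zhang [Z] | $\tilde O(k^3)$ | polynomial | $\mathrm{poly}(k)$ exponentials | constant |
| Cai, Chen, Shao, Wang [C2] | $\tilde O(k)$ | $\tilde O(k)$ | Haar–Fourier expansion | constant |
| [C2] | $\tilde O(k)$ | $\tilde O(k)^{O(k)}$ | $k$ exponentials | constant |

Thus [C2] settles the sample and time complexity for $d=1$ at constant accuracy. Three questions remain.

1. **Nearly proper recovery.** A Haar–Fourier atom can contain many frequencies. The polynomial-time bounds I know for output sparsity on the whole window are at least quadratic in $k$. Li, Liu and Moitra [LLM] obtain $\tilde O(k)$ exponentials, but only on a smaller interval and under a bound on the coefficients. See also open question 3 in [C1].
2. **High accuracy.** The sparsity estimate underlying [C2] is polynomial in $1/\delta$, and its constant $c$ in (1) is unspecified. A constant of about $1+\sqrt2$ is reported in [SSWZ] for a slower algorithm.
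3. **Higher dimensions.** The algorithm of Jin, Liu and Song [JLS] needs a frequency gap. I know of no efficient algorithm without one for $d\ge2$.

### New results

We count real arithmetic, rounding, elementary functions and uniform random draws at unit cost. Constants $C$ and implied constants depend only on $d$. Throughout, $k,F\ge1$ and $\varepsilon,\delta,\rho\in(0,1/2)$.

**Theorem 1.** Fix $d$, and put $L=\log\frac{k}{\varepsilon\delta\rho}$ and $H=\log\frac{kF}{\varepsilon\delta}$. There is a randomized algorithm that takes
$$m=O\big(k\,\varepsilon^{-4}L^{3d+2}H\log H\big)$$
nonadaptive samples, runs in time $O(mL)$, and outputs $y$ such that, with probability at least $1-\rho$,
$$\|y-f\|\le(1+\varepsilon)\|g\|+\delta\|f\|.$$
The output is a sum of $O(L^d)$ explicit windows, each multiplied by a sum of $O(k\varepsilon^{-2}L^{2d})$ exponentials.

**Theorem 2.** Let $d=1$. Using the samples of Theorem 1 with $\varepsilon=1/10$ and accuracy $\delta/C$, and additional time polynomial in $k$ and $\log(1/\delta)$, one can compute
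$$\tilde f(t)=\sum_{l=1}^{k'}\tilde c_le^{i\tilde\omega_lt},\qquad \tilde\omega_l\in\mathbb R,\qquad k'=O\big(k\log^9(k/\delta)\big),$$
such that $\|\tilde f-f\|\le3\|g\|+\delta\|f\|$ with probability at least $1-\rho$.

The sample counts and the output sparsity are optimal in $k$ up to logarithms. The constant $1+\varepsilon$ cannot be replaced by a constant below $1$, since $(f,g)$ and $(-f,-g)$ give the same data when $g=-f$.

Theorem 2 does not claim nearly linear time, and its output frequencies need not lie in $[-F,F]$. We do not settle whether exactly $k$ exponentials can be found in polynomial time.

### The idea

A span of exponentials is closed under differentiation. We apply a Poincaré inequality after demodulating by a trial frequency. For all but a few trial frequencies, it shows that every element of the span is dominated by its gradient. The gradient lies in the span again, so the inequality can be iterated. This makes smoothly windowed signals sparse on the integer lattice, to very high accuracy, and gives Theorem 1. We derive the Poincaré inequality from a Sobolev identity in Adcock and Sui [AS], who also treat a function together with its gradient.

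For Theorem 2, we assign the damped exponential $e^{-at}$ the cost $1+\sqrt{\operatorname{Re}a}$. Up to logarithms, this many real frequencies suffice to imitate it. We show that $f$ has a description of total cost $\tilde O(k)$ near each endpoint, and that a greedy algorithm finds a comparable one.

Several ideas are borrowed:

- The frequency-domain Christoffel function in Proposition 4 appears in Ostrovskii [O].
- Multiscale treatment of the endpoints appears in [O] and [C2], and the latter also reduces to a sparse FFT. Our windows are of Coifman–Meyer type.
- Lemma 6 uses the hashing method of [GMS, HIKP].
- The multiplier in Lemma 7 is in the spirit of Halász's work on Turán's power sums.
- Section 5 uses Carleson-type contours and a weighted form of the adaptive Fourier decomposition of Qian and Wang [QW].

Standard Hardy space facts can be found in [G].

## 2. Windowed exponential sums are sparse

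Write $e(\theta)=e^{2\pi i\theta}$, $e_n(t)=e(n\cdot t)$ and $\hat u(n)=\int_{[0,1]^d}u\,\overline{e_n}$ for $n\in\mathbb Z^d$.

We use Erdélyi's inequality [E, Theorem 2.3]: a univariate sum $u$ of $k$ exponentials with real frequencies satisfies
$$\max_{[0,1]}|u|\le\tfrac{\pi k}{2}\|u\|. \tag{2}$$
It has the following standard consequence.

**Lemma 3.** If $f\in\mathcal E(k,F)$, then $\|\partial_if\|\le(F+5k^2)\|f\|$.

*Proof.* By Fubini we may take $d=1$. Apply Gram–Schmidt to the exponentials to get an orthonormal basis $(v_j)$ of their span. Differentiation is upper triangular in this basis, with diagonal entries $i\omega_j$. For $l<j$, integration by parts gives
$$\langle v_j',v_l\rangle=v_j(1)\overline{v_l(1)}-v_j(0)\overline{v_l(0)}.$$
The strictly upper triangular part therefore has Frobenius norm at most $\sum_j(|v_j(0)|^2+|v_j(1)|^2)$. By (2), this is at most $\pi^2k^2/2$. ∎

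**Proposition 4.** Let $V$ be the span of $k$ exponentials on $\mathbb R^d$, and let $R\ge8$. There is a set $S\subset\mathbb Z^d$ with $|S|\le2kR^d$ such that, for all $f\in V$, all smooth $w$ supported in $[\frac18,\frac78]^d$, and all integers $p\ge d$,
$$\Big(\sum_{n\notin S}|\widehat{wf}(n)|^2\Big)^{1/2}\le2^d\Big(\frac{\sqrt d}{R}\Big)^p\max_{|\alpha|=p}\|\partial^\alpha w\|_\infty\,\|f\|.$$

*Proof.* The Sobolev orthogonality of the Legendre basis [AS, §3.2] states that, for the uniform probability measure on $(-1,1)^d$,
$$\sum_i\int(1-y_i^2)|\partial_iu|^2=\sum_{m\in\mathbb N_0^d}\lambda_m|u_m|^2,\qquad\lambda_m=\sum_im_i(m_i+1).$$
Here $u_m$ are the Legendre coefficients of $u$, and $\lambda_m\ge2$ for $m\ne0$. Let $Q=[0,1/R]^d$, with its normalized $L^2$ norm $\|\cdot\|_Q$. Rescaling gives the Poincaré inequality
$$\|u\|_Q^2\le|\langle u,1\rangle_Q|^2+\frac1{8R^2}\sum_i\|\partial_iu\|_Q^2. \tag{3}$$

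Let $(v_j)$ be an orthonormal basis of $V$ for $\|\cdot\|_Q$, and put $\ell(n)=\sum_j|\langle v_j,e_n\rangle_Q|^2$. Parseval's identity for the functions $v_j1_Q$ on the unit cube gives $\sum_n\ell(n)\le kR^d$. So $S=\{n:\ell(n)>7/8\}$ has at most $2kR^d$ elements.

If $n\notin S$ and $e_nu\in V$, then $|\langle u,1\rangle_Q|^2\le\frac78\|u\|_Q^2$. Hence (3) gives
$$\|u\|_Q^2\le R^{-2}\sum_i\|\partial_iu\|_Q^2. \tag{4}$$

For smooth $\phi$ supported in $[\frac18,\frac78]^d$, define
$$c_n^\phi(t)=\int f(\tau)\phi(\tau-t)\overline{e_n(\tau)}\,d\tau,\qquad E(\phi)=\sum_{n\notin S}\|c_n^\phi\|_Q^2.$$
The function $e_nc_n^\phi=\int f(\cdot+\tau)\phi(\tau)\overline{e_n(\tau)}\,d\tau$ belongs to $V$, and $\partial_ic_n^\phi=-c_n^{\partial_i\phi}$. So (4) gives
$$E(\phi)\le R^{-2}\sum_iE(\partial_i\phi).$$
For $t\in Q$, the function $\phi(\cdot-t)$ is supported in the unit cube, so Parseval gives $E(\phi)\le\|\phi\|_\infty^2\|f\|^2$. Iterating $r$ times,
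$$E(\phi)^{1/2}\le(\sqrt d/R)^r\max_{|\beta|=r}\|\partial^\beta\phi\|_\infty\|f\|. \tag{5}$$

The fundamental theorem of calculus in each variable gives $|u(0)|\le\sum_{\alpha\in\{0,1\}^d}R^{-|\alpha|}\|\partial^\alpha u\|_Q$. Since $\widehat{wf}(n)=c_n^w(0)$, the quantity to be bounded is at most
$$\sum_{\alpha\in\{0,1\}^d}R^{-|\alpha|}E(\partial^\alpha w)^{1/2}.$$
Apply (5) with $r=p-|\alpha|$. ∎

Call $w$ *regular* if $|w|\le1$ and $\|\partial^\alpha w\|_\infty\le(A|\alpha|^2)^{|\alpha|}$ for all $\alpha\neq0$. Here $A\ge2$ is an absolute constant, fixed in §3.1.

**Corollary 5.** Let $w$ be regular and supported in $[\frac18,\frac78]^d$, let $f\in\mathcal E(k,F)$, and let $0<\eta<1/2$. There is a trigonometric polynomial $a$ with $\|wf-a\|\le\eta\|f\|$ that has $O(k\log^{2d}(1/\eta))$ terms and frequencies in $[-N,N]^d$, where $N=O((F+k^2)/\eta)$.

*Proof.* Take $p=d+\lceil\log_2(2/\eta)\rceil$ and $R=2\sqrt dAp^2$ in Proposition 4. The coefficients outside $S$ have $\ell^2$ norm at most $\eta\|f\|/2$. By Lemma 3, $\|\nabla(wf)\|\le C(F+k^2)\|f\|$, so the same holds for the coefficients outside $[-N,N]^d$. ∎

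## 3. Proof of Theorem 1

### 3.1 Windows

Let $b(t)=e^{-1/t}$ for $t>0$ and $b(t)=0$ otherwise. Put
$$\Theta(t)=\frac\pi2\,\frac{b(t-1)}{b(t-1)+b(2-t)},\qquad W(t)=\sin\Theta(t)\cos\Theta(t/2).$$
Then $W$ is supported in $[1,4]$, and $W(t)^2=\sin^2\Theta(t)-\sin^2\Theta(t/2)$.

Let $J$ be the least integer with $h:=2^{1-J}\le\delta^2/(20dk^2)$. For $3\le j\le J$, define
$$w_j(t)=W(2^jt),\qquad w_{-j}(t)=w_j(1-t),\qquad w_0(t)=\sin\Theta(4t)\sin\Theta(4-4t).$$
By telescoping, $\sum_jw_j^2\le1$, with equality on $[h,1-h]$.

Put $I_j=2^{-j}[\frac12,\frac92]$, $I_{-j}=1-I_j$ and $I_0=[0,1]$. These intervals lie in $[0,1]$, and each point belongs to at most nine of them. When $I_j$ is rescaled to $[0,1]$, the window $w_j$ becomes one of three fixed functions supported in $[\frac18,\frac78]$.

The function $b$ is in the Gevrey class of order two. This class is closed under products and under composition with analytic functions. We can therefore fix $A$ so that the three rescaled windows are regular, as are the cutoffs
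$$\chi_+(t)=\sin^2\Theta(4-4t),\qquad\chi_-(t)=\cos^2\Theta(4t).$$

In dimension $d$, use the $O(J^d)$ boxes $D=I_{j_1}\times\dots\times I_{j_d}$ and the product windows $w_D$. These are also regular after rescaling. Applying (2) along coordinate lines gives
$$\Big\|\Big(1-\sum_Dw_D^2\Big)f\Big\|\le\sqrt{2dh}\,\frac{\pi k}2\|f\|\le\frac\delta2\|f\|. \tag{6}$$

### 3.2 A sparse Fourier subroutine

We include a proof because we need the constant $1+\varepsilon$ in the distance to the sparse signal, rather than to the data.

**Lemma 6.** Given $s,N\ge1$ and $\varepsilon,\eta,\rho\in(0,1/2)$, put $\Lambda=\log\frac s{\varepsilon\eta\rho}$ and $\ell=\lceil\log_2(2N+1)\rceil$. There is an algorithm that takes $m=O(s\varepsilon^{-4}\Lambda^2\ell\log\ell)$ nonadaptive samples of $u\in L^2(\mathbb T^d)$, runs in time $O(m\Lambda)$, and outputs a trigonometric polynomial $z$ with $O(s/\varepsilon^2)$ terms. For each $s$-term trigonometric polynomial $a$ with frequencies in $[-N,N]^d$, with probability at least $1-\rho$,
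$$\|z-a\|\le(1+\varepsilon)\|u-a\|+\eta\|u\|.$$

*Proof.* Set
$$K=s+\lceil4s/\varepsilon^2\rceil,\qquad P=\lceil3\cdot10^7K/\varepsilon^2\rceil,\qquad q=\lceil\log_2(130\sqrt K/\eta)\rceil,$$
and let $M\in[8qP,16qP)$ be a power of two. For the analysis, put $T=\operatorname{supp}\hat a$, $\nu=\|u-a\|$ and $\lambda=20\nu/\sqrt P+2^{-q}\|u\|$.

*Hashing.* Let
$$G(\theta)=\Big(\frac1P\sum_{j=0}^{P-1}e(j\theta)\Big)^q=\sum_jG_je(j\theta).$$
Then $|G|\le1$, and $|G(\theta)|\le2^{-q}$ when $\operatorname{dist}(\theta,\mathbb Z)\ge1/P$. Also $|G(\theta)-1|\le2\pi qP|\theta|<1/2$ when $|\theta|\le1/(2M)$.

For $\sigma,\tau\in\mathbb T^d$, at most $M$ samples and one FFT give all the values
$$Y_b(\tau)=\sum_jG_je(-jb/M)\,u(\tau+j\sigma),\qquad 0\le b<M.$$
For fixed $\sigma$, the Fourier coefficients of $Y_b$ are $\hat u(n)G(n\cdot\sigma-b/M)$.

Fix $n$. Let $b(n)/M$ be nearest to $n\cdot\sigma$ modulo $1$, and put $\gamma_n=G(n\cdot\sigma-b(n)/M)$, so that $|\gamma_n|\ge1/2$. Write
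$$Y_{b(n)}=\gamma_n\hat u(n)e_n+r_n.$$
Say that $n'\ne n$ *collides* if $\operatorname{dist}((n'-n)\cdot\sigma,\mathbb Z)\le2/P$. For uniform $\sigma$, this has probability $4/P$. A noncolliding frequency enters $r_n$ with a factor of modulus at most $2^{-q}$.

By a union bound and Markov's inequality, with probability at least $0.98$ no element of $T$ collides, and the colliding frequencies have total energy at most $400\nu^2/P$. Call such a $\sigma$ *good for $n$*. In that case $\|r_n\|\le\lambda$, so $|r_n(\tau)|\le10\lambda$ with probability at least $0.99$ for uniform $\tau$.

*Location.* Suppose that $n\in T$, $|\hat u(n)|>100\lambda$, and $\sigma$ is good for $n$. Let $\tau'$ be $\tau$ with $2^{-r}$ added to coordinate $i$. With probability at least $0.98$, the argument of $Y_{b(n)}(\tau')\overline{Y_{b(n)}(\tau)}$ is within $2\arcsin(1/5)<\pi/2$ of $2\pi n_i/2^r$.

Given $n_i\bmod2^{r-1}$, the two possible values of $e(n_i/2^r)$ are antipodal, so this argument determines the next bit. Taking majorities over $O(\log(2d\ell))$ draws of $\tau$ recovers all $d\ell$ bits, and hence $n$, with probability at least $0.9$.

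Run this procedure for all $b$ using the same samples, and repeat for $O(\log(s/\rho))$ independent $\sigma$. We obtain a list $\mathcal L$ of $O(M\log(s/\rho))$ frequencies. With probability at least $1-\rho/2$, it contains every $n\in T$ with $|\hat u(n)|>100\lambda$.

*Estimation.* For fresh $(\sigma,\tau)$, the number $Y_{b(n)}(\tau)\overline{e_n(\tau)}/\gamma_n$ is within $20\lambda$ of $\hat u(n)$ with probability at least $0.97$. Take medians of the real and imaginary parts over $O(\Lambda)$ draws. With probability at least $1-\rho/2$, the resulting estimates satisfy $|\zeta_n-\hat u(n)|\le30\lambda$ for all $n\in\mathcal L$.

*Selection.* Let $S\subset\mathcal L$ index the $K$ largest $|\zeta_n|$, or let $S=\mathcal L$ if the list is shorter. Output $z=\sum_{n\in S}\zeta_ne_n$.

Let $n\in T\setminus S$. If $n\notin\mathcal L$, then $|\hat u(n)|\le100\lambda$. Otherwise $|S\setminus T|\ge K-s$, so some $n'\in S$ has $|\hat u(n')|\le\nu/\sqrt{K-s}$. It follows that $|\hat u(n)|\le\nu/\sqrt{K-s}+60\lambda$.

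Now use the decomposition
$$\hat z-\hat a=(\zeta-\hat u)1_S+(\hat u-\hat a)1_{S\cup T}-\hat u1_{T\setminus S}.$$
It gives
$$\|z-a\|\le\Big(1+\sqrt{\tfrac s{K-s}}\Big)\nu+130\sqrt K\lambda\le(1+\varepsilon)\nu+\eta\|u\|.$$
The algorithm uses $O(\Lambda\ell\log\ell)$ FFTs of length $M=O(s\varepsilon^{-4}\Lambda)$, which gives the stated costs. ∎

### 3.3 Assembly

Let $\eta=\min\{\varepsilon/2,\ \delta/(8\cdot3^d)\}$. Rescale each box $D$ to the unit cube. This does not increase the frequencies of $f$, so Corollary 5 applies to $w_Df$.

Run Lemma 6 on $w_Dx$, with $s,N$ from Corollary 5, accuracies $\varepsilon/2$ and $\eta$, and failure probability $\rho$ divided by the number of boxes. After scaling back, with probability at least $1-\rho$ all the outputs $z_D$ satisfy
$$\|z_D-w_Df\|_{L^2(D)}\le(1+\varepsilon)\|w_Dg\|+4\eta\|f\|_{L^2(D)}.$$
Since $\sum_Dw_D^2\le1$ and the boxes have overlap at most $9^d$,
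$$\Big(\sum_D\|z_D-w_Df\|_{L^2(D)}^2\Big)^{1/2}\le(1+\varepsilon)\|g\|+\frac\delta2\|f\|. \tag{7}$$

Output $y=\sum_Dw_Dz_D$. By pointwise Cauchy–Schwarz, $\|\sum_Dw_D(z_D-w_Df)\|$ is at most the left side of (7). Adding (6) proves the error bound.

There are $O(L^d)$ calls, each with $s=O(kL^{2d})$, $\Lambda=O(L)$ and $\ell=O(H)$. This proves Theorem 1. ∎

## 4. A cheap description near an endpoint

From now on $d=1$. Let $\|\cdot\|_+$ be the norm of $L^2(0,\infty)$. For $\operatorname{Re}a>0$, define
$$\psi_a(t)=\sqrt{2\operatorname{Re}a}\,e^{-at},\qquad (S_au)(t)=u(t)-2\operatorname{Re}a\int_0^te^{-a(t-\tau)}u(\tau)\,d\tau.$$
The operator $S_a$ multiplies Laplace transforms by $(z-\bar a)/(z+a)$. These operators are therefore commuting isometries, and $I-S_aS_a^*$ is the orthogonal projection onto the unit vector $\psi_a$.

For a finite multiset $Z$ in the right half-plane, put
$$S_Z=\prod_{a\in Z}S_a,\qquad B_Z(s)=\prod_{a\in Z}\frac{s-a}{s+\bar a},\qquad\operatorname{cost}(Z)=\sum_{a\in Z}\big(1+\sqrt{\operatorname{Re}a}\big).$$
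The space $K_Z=\ker S_Z^*$ is spanned by the functions $t^re^{-at}$ with $r$ less than the multiplicity of $a$. Let $P_Z$ be its orthogonal projection. Then
$$\|S_Z^*v\|_+=\|v-P_Zv\|_+,\qquad S_Z^*\psi_s=B_Z(s)\psi_s. \tag{8}$$

A *tile of level* $Y\in2^{\mathbb Z}$ is a closed square
$$\{s:\ Y\le\operatorname{Re}s\le2Y,\ \ mY\le\operatorname{Im}s\le(m+1)Y\},\qquad m\in\mathbb Z.$$
On a tile, the distance to any fixed point of the closed left half-plane varies by a factor of less than $3$.

Fix $V=\operatorname{span}\{e^{i\omega_jt}:j\le k\}$, and put
$$U(s)=\sum_{j=1}^k\frac1{|s+i\omega_j|}.$$
The next lemma extends the principle behind (4), that a function is controlled by its demodulated derivative, to complex frequencies.

**Lemma 7.** Let $q=\lceil\log_22k\rceil$. Suppose that $Y=\operatorname{Re}s\ge1$ and $\sqrt Y\,U(s)\le1/(32q)$. Then every $u\in V$ satisfies:

- (a) $|u(0)|\le C\|u'+su\|$;
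- (b) if $Y=1$, then $\|u\|\le8U(s)\|u'+su\|$.

*Proof.* Write $d_j=|s+i\omega_j|$ and $U=U(s)$.

(a) Put $r_j=8qUd_j$ and
$$\Psi(\xi)=\prod_j\Big(1-\operatorname{sinc}^{2q}\frac{\xi+\omega_j}{r_j}\Big),\qquad\operatorname{sinc}x=\frac{\sin x}x.$$
Then $0\le\Psi\le1$ and $\Psi(-\omega_j)=0$. Since $\sum_j2q/r_j=1/4$, the function $\Psi$ is the Fourier transform of a measure on $[-\frac14,\frac14]$.

Let $E(z)=\int_0^{1/2}e^{-(\bar s+z)t}dt$. There is $\phi_0\in L^2[0,1]$ whose Laplace transform on the imaginary axis is
$$\Phi_0(i\xi)=e^{-i\xi/4}\Psi(\xi)E(i\xi),$$
and $\|\phi_0\|\le(2Y)^{-1/2}$.

Let $\Phi$ be the outer factor of $\Phi_0$ in $H^2$ of the right half-plane. It is the Laplace transform of some $\phi\in L^2(0,\infty)$ with the same norm as $\phi_0$. Multiplication by the inner factor preserves $L^2(1,\infty)$, so its adjoint on $L^2(\mathbb R)$ preserves $L^2(-\infty,1)$. This adjoint maps $\phi_0$ to $\phi$, so $\phi$ is supported in $[0,1]$.

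Thus $\Phi$ is entire and $|\Phi|=|\Phi_0|$ everywhere on the axis. In particular $\Phi(-i\omega_j)=0$, which means that $\int_0^1\phi u=0$ for all $u\in V$.

We next bound $|\Phi(s)|$ from below. The function $-\log(1-\operatorname{sinc}^{2q}x)$ has integral at most $C$ over $[-2,2]$, and is at most $2\cdot4^{-q}$ elsewhere. For $|\xi+\omega_j|\le2r_j$ we have $|s-i\xi|\ge d_j/2$, because $2r_j\le d_j/2$. Hence
$$\frac1\pi\int\frac{-Y\log\Psi(\xi)}{|s-i\xi|^2}\,d\xi\le\sum_j\Big(\frac{CYr_j}{d_j^2}+2\cdot4^{-q}\Big)\le CqYU^2+1\le C.$$
The Poisson integral of $\log|E|$ at $s$ is at least $\log|E(s)|$, and $E(s)\ge1/(4Y)$. Since $\Phi$ is outer, $|\Phi(s)|\ge1/(CY)$.

With $v=u'+su$, we have
$$u(t)=u(0)e^{-st}+\int_0^te^{-s(t-\tau)}v(\tau)\,d\tau,$$
and the last term has norm at most $\|v\|/Y$. Integrating against $\phi$ gives $|u(0)\Phi(s)|\le\|\phi\|\,\|v\|/Y$. This proves (a).

(b) Let $\xi=\operatorname{Im}s$ and $\tau_j=\pi/|\xi+\omega_j|$. Since every $d_j\ge32$, we have $\tau:=\sum_j\tau_j\le3.2\,U\le0.1$.

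Averaging a function with its translate by $\tau_j$ annihilates $e^{i(\xi+\omega_j)t}$. So on every interval $I$ of length at least $\tau$, the function $v=e^{i\xi t}u$ has mean zero under some probability measure. This gives $\|v\|_{L^2(I)}\le|I|\,\|v'\|_{L^2(I)}$.

Partition $[0,1]$ into intervals with lengths in $[\tau,2\tau]$. Then
$$\|u\|\le2\tau\|u'+i\xi u\|\le2\tau\big(\|u'+su\|+\|u\|\big),$$
which proves (b). ∎

**Proposition 8.** Let $\chi\in\{\chi_+,\chi_-\}$ and $0<\eta<1/2$. There is a multiset $Z\subset\{\operatorname{Re}a\ge1\}$ of cost $O(k\log^5(k/\eta))$ such that
$$\|S_Z^*(\chi f)\|_+\le\eta\|f\|\qquad\text{for all }f\in V.$$

*Proof.* Let $p\ge\lceil\log_22k\rceil$ be an integer to be chosen, and let $R=16Ap^2$. Call a tile of level $Y\ge1$ *heavy* if it contains a point with $\sqrt{\operatorname{Re}s}\,U(s)>1/R$.

*Counting heavy tiles.* Since $U(s)\le k/\operatorname{Re}s$, heavy tiles have $Y\le k^2R^2$. On the left edge of a heavy tile, $U\ge\lambda:=1/(3R\sqrt{2Y})$. The terms of $U$ with $|s+i\omega_j|>2k/\lambda$ contribute at most $\lambda/2$. Integrating the other terms along the line $\operatorname{Re}s=Y$ gives
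$$|\{\xi:U(Y+i\xi)\ge\lambda\}|\le\frac{2k}\lambda\int_{|x|\le2k/\lambda}\frac{dx}{\sqrt{Y^2+x^2}}\le CkR\sqrt Y\log(kR).$$
So level $Y$ has at most $CkR\log(kR)/\sqrt Y$ heavy tiles, and
$$\sum_{\text{heavy tiles}}\sqrt Y\le CkR\log^2(kR). \tag{9}$$

Let $\Omega$ be the union of the heavy tiles. By (9), its boundary has length at most $C(kR)^3$. Let $Z$ consist of $p$ copies of the centre of each heavy tile. Then $\operatorname{cost}(Z)\le CpkR\log^2(kR)$. Also $|B_Z|\le2^{-p}$ on $\Omega$, because $|s-a|/|s+\bar a|\le1/2$ on a tile with centre $a$.

*A contour representation.* Write $f=\sum_jc_je^{i\omega_jt}$. Recall that $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac34,\infty)$. For $\operatorname{Re}s>0$, put
$$\Phi(s)=\int_{\mathbb R}\chi fe^{st}dt=\Phi_1(s)+\Phi_2(s),$$
where
$$\Phi_1(s)=\int_0^1\chi fe^{st}dt,\qquad\Phi_2(s)=\sum_j\frac{c_j}{s+i\omega_j}.$$
Fourier inversion gives
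$$\chi(t)f(t)=\frac1{2\pi i}\int_{\operatorname{Re}s=1}\Phi(s)e^{-st}ds. \tag{10}$$
Let $\Gamma_0$ be the part of this line that lies in $\Omega$.

*Outside $\Gamma_0$.* The operator $\partial+s$ is invertible on $V$. Integrating by parts $p$ times,
$$\Phi(s)=(-1)^p\int_0^1\chi^{(p)}\cdot\big((\partial+s)^{-p}f\big)\,e^{st}dt.$$
On the line outside $\Gamma_0$ we have $RU(s)\le1$, so Lemma 7(b) gives
$$|\Phi(s)|\le e\,(8Ap^2U(s))^p\|f\|\le e\,2^{-p}RU(s)\|f\|.$$
The $L^2$ norm of $U$ on the line is at most $k\sqrt\pi$. By Plancherel, this part of (10) has $\|\cdot\|_+$ norm at most $CkR2^{-p}\|f\|$.

*On $\Gamma_0$.* Here $|\Phi_1|\le e\|f\|$. The function $\Phi_2$ is analytic in the right half-plane. By Cauchy's theorem on the heavy tiles, its integral can be moved from $\Gamma_0$ to $\Gamma_1=\partial\Omega\setminus\Gamma_0$.

By continuity, points of $\Gamma_1$ satisfy the hypothesis of Lemma 7. Since $\Phi_2(s)=((\partial+s)^{-1}f)(0)$, part (a) gives $|\Phi_2|\le C\|f\|$ on $\Gamma_1$.

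Thus the remaining part of (10) is a superposition of functions $e^{-st}$ with $s\in\Omega$, with total coefficient mass at most $C(kR)^3\|f\|$. By (8), $S_Z^*$ multiplies each of these functions by a number of modulus at most $2^{-p}$. Therefore
$$\|S_Z^*(\chi f)\|_+\le C(kR)^32^{-p}\|f\|.$$
Choosing $p=O(\log(k/\eta))$ large enough finishes the proof. ∎

## 5. Finding the description

The set $Z$ depends on the unknown frequencies. The next lemma lets a greedy algorithm compete with it. We use the function
$$\mu_Z(s)=\sum_{a\in Z}\frac{4\operatorname{Re}s\operatorname{Re}a}{|s+\bar a|^2}=\sum_{a\in Z}\big(1-|B_{\{a\}}(s)|^2\big)\ge1-|B_Z(s)|^2.$$

**Lemma 9.** Let $Z\subset\{\operatorname{Re}a\ge1\}$ have cost at most $\kappa$, where $\kappa\ge2$. For every $v\in L^2(0,\infty)$, there is $s$ with $\operatorname{Re}s>0$ such that
$$\frac{|\langle v,\psi_s\rangle|^2}{\operatorname{cost}(s)}\ge\frac{\|P_Zv\|_+^2}{C\kappa\log^2\kappa}.$$

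*Proof.* We may assume that $u:=P_Zv\neq0$. Let $\mathcal T$ be the set of tiles containing a point where $\mu_Z\ge1/2$. Since
$$\mu_Z(s)\le4\min\{\kappa\operatorname{Re}s,\ \kappa^2/\operatorname{Re}s\},$$
these tiles occupy $O(\log\kappa)$ levels.

The function $\mu_Z$ varies by a bounded factor on each tile, and
$$\int\mu_Z(Y+i\xi)\,d\xi=4\pi Y\sum_{a\in Z}\frac{\operatorname{Re}a}{Y+\operatorname{Re}a}.$$
So $\mathcal T$ has at most $C\sum_a\operatorname{Re}a/(Y+\operatorname{Re}a)$ tiles of level $Y$. Writing $Y_Q$ for the level of a tile $Q$, and summing over levels,
$$\sum_{Q\in\mathcal T}\big(1+\sqrt{Y_Q}\big)\le C\kappa\log\kappa. \tag{11}$$

Let $\Omega$ be the union of these tiles. It contains $Z$ in its interior, and $|B_Z|^2\ge1/2$ on $\partial\Omega$.

Let $\mathscr Lu$ be the rational Laplace transform of $u$, and put $\Phi(s)=-B_Z(s)(\mathscr Lu)(-s)$. The poles in the right half-plane cancel, and $\Phi$ vanishes at infinity. Since $|B_Z|=1$ on the axis, $\Phi\in H^2$ with norm $C\|u\|_+$. The residue theorem gives
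$$u(t)=\frac1{2\pi i}\oint_{\partial\Omega}\frac{\Phi(s)}{B_Z(s)}e^{-st}ds.$$

Apply the sub-mean-value inequality to $|\Phi|^2$ on discs of radius $Y/2$, and use the $H^2$ bound on vertical lines. This shows that $\sum_Q Y\max_Q|\Phi|^2\le C\|u\|_+^2$, where the sum runs over the tiles of any one level $Y$. By Cauchy–Schwarz,
$$\|u\|_+^2=\langle u,v\rangle\le C\sum_{Q\in\mathcal T}\sqrt{Y_Q}\max_Q|\Phi|\,\max_{s\in Q}|\langle\psi_s,v\rangle|\le C\sqrt{\log\kappa}\,\|u\|_+\Big(\sum_{Q\in\mathcal T}\max_{s\in Q}|\langle\psi_s,v\rangle|^2\Big)^{1/2}.$$
The last sum is therefore at least $\|u\|_+^2/(C\log\kappa)$. Comparing with (11) proves the lemma. ∎

**Proposition 10.** Suppose we are given $\kappa\ge2$, $0<\eta<1/2$, and $v=\sum_{b\in X}c_be^{-bt}$ with all $\operatorname{Re}b>0$. In time polynomial in $\kappa$, $|X|$ and $\log(1/\eta)$, one can compute a sum $\tilde v$ of $O(\kappa\log^4(\kappa/\eta))$ exponentials with real frequencies such that
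$$\|v-\tilde v\|\le1.05\,\|S_Z^*v\|_++2\eta\|v\|_+$$
for every $Z\subset\{\operatorname{Re}a\ge1\}$ of cost at most $\kappa$.

*Proof.* Starting from $v_0=v$, we choose points $a_1,a_2,\dots$ and set
$$\gamma_l=\langle v_{l-1},\psi_{a_l}\rangle,\qquad v_l=S_{a_l}^*v_{l-1}.$$
Then
$$v_{l-1}=\gamma_l\psi_{a_l}+S_{a_l}v_l,\qquad\|v_l\|_+^2=\|v_{l-1}\|_+^2-|\gamma_l|^2. \tag{12}$$
By (8), each step multiplies $c_b$ by $(b-a_l)/(b+\bar a_l)$. So every $v_l$ lies in $K_X$, and all the norms and inner products have explicit formulas.

*A good choice exists.* The operators $S_a^*$ are commuting contractions, so $\|S_Z^*v_l\|_+\le\|S_Z^*v\|_+$. Suppose that $\|v_l\|_+>1.05\|S_Z^*v\|_+$. Then $\|P_Zv_l\|_+^2\ge0.09\|v_l\|_+^2$ by (8). Lemma 9 gives a point $s$ with
$$|\langle v_l,\psi_s\rangle|^2\ge\theta\operatorname{cost}(s)\|v_l\|_+^2,\qquad\theta=\frac1{C\kappa\log^2\kappa}. \tag{13}$$

*A finite search suffices.* Since $v_l\in K_X$, (8) and (13) imply
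$$\theta\le\|P_X\psi_s\|_+^2=1-|B_X(s)|^2\le\mu_X(s).$$
So some term of $\mu_X(s)$, say that of $b\in X$, is at least $\theta'=\theta/|X|$. This forces
$$\operatorname{Re}s\ge\theta'\operatorname{Re}b/4,\qquad|s+\bar b|\le4\operatorname{Re}b/\theta'.$$
For each $b$, take a net of this region with mesh $\sqrt\theta\,\theta'\operatorname{Re}b/C$. The union $\mathcal C$ of these nets has size polynomial in $\kappa$ and $|X|$.

We have $\|\psi_s-\psi_a\|_+\le C|s-a|/\operatorname{Re}s$ whenever $|s-a|\le\operatorname{Re}s/2$. So if the constant in the mesh is large enough, some $a\in\mathcal C$ has $\|\psi_s-\psi_a\|_+\le\sqrt\theta/2$ and $\operatorname{cost}(a)\le2\operatorname{cost}(s)$. Then (13) gives
$$|\langle v_l,\psi_a\rangle|^2\ge\tfrac\theta8\operatorname{cost}(a)\|v_l\|_+^2. \tag{14}$$

*The greedy algorithm.* At each step, choose any $a\in\mathcal C$ satisfying (14). Stop when there is none, or when $\|v_l\|_+\le\eta\|v\|_+$.

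By (12), a step multiplies the squared norm by at most $\exp(-\theta\operatorname{cost}(a)/8)$. By (14), a single step has cost at most $8/\theta$. So the total cost, and hence the number $n$ of steps, is at most
$$\kappa'=\frac8\theta\big(1+2\log(1/\eta)\big).$$
At termination, $\|v_n\|_+\le\max\{1.05\|S_Z^*v\|_+,\ \eta\|v\|_+\}$. By (12), the function
$$v^\sharp=\sum_{l=1}^n\gamma_lS_{a_1}\cdots S_{a_{l-1}}\psi_{a_l}$$
satisfies $\|v-v^\sharp\|_+=\|v_n\|_+$.

*Removing the damping.* Let $Y=\operatorname{Re}a$ and $\sigma=1/\operatorname{cost}(a)$. On the Bernstein ellipse of $[0,1]$ with parameter $e^\sigma$, we have $\operatorname{Re}t\ge-\sigma^2/2$, so $|e^{-Yt}|\le e$. Chebyshev interpolation therefore approximates $e^{-Yt}$ uniformly on $[0,1]$ to within $\beta$, by a polynomial $p_a$ of degree
$$m_a=O\big(\operatorname{cost}(a)\log(\kappa'/\beta)\big).$$

Replace $e^{-at}$ by $p_a(t)e^{-i(\operatorname{Im}a)t}$ in every $\psi_a$ and $S_a$ appearing in $v^\sharp$. Each $S_a$ is causal, so it acts as a contraction on $L^2[0,1]$. The replacement changes each operator and each $\psi_a$ by at most $2\kappa'^2\beta$ in norm. Since $n\le\kappa'$ and $|\gamma_l|\le\|v\|_+$, telescoping shows that the total change is at most $\eta\|v\|_+/2$ when $\beta=\eta/(C\kappa'^4)$.

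The resulting function has a rational Laplace transform that vanishes at infinity, with denominator dividing
$$\prod_{l=1}^n(z+i\operatorname{Im}a_l)^{m_{a_l}+1}.$$
Partial fractions express it as $\sum_\xi q_\xi(t)e^{i\xi t}$, with real $\xi$ and polynomials $q_\xi$ satisfying
$$\sum_\xi(\deg q_\xi+1)\le\sum_l(m_{a_l}+1)=O\big(\kappa\log^4(\kappa/\eta)\big).$$

Finally, substitute $(e^{i\tau t}-1)/(i\tau)$ for $t$ in each $q_\xi$. This turns $q_\xi(t)e^{i\xi t}$ into a sum of $\deg q_\xi+1$ exponentials. It changes $t^r$ by at most $r\tau/2$ on $[0,1]$. Choose $\tau>0$ from the computed coefficients so that the total change is at most $\eta\|v\|_+/2$. ∎

### Proof of Theorem 2

Let $\eta=\delta/C$ for a large constant $C$, and write $\mathcal N=\|f\|+\|g\|$. Run Theorem 1 with $\varepsilon=1/10$ and accuracy $\eta$, and assume that (7) holds.

Split the output as $y=y_++y_-$, where
$$y_+=\sum_{j\ge0}w_jz_j,\qquad y_-=\sum_{j<0}w_jz_j.$$
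Let $E_+^2$ and $E_-^2$ be the corresponding parts of the sum in (7). Then
$$E_++E_-\le\sqrt2\,\big(1.1\|g\|+\eta\|f\|\big).$$
Since $\sum_{j\ge0}w_j^2=\chi_+$ on $[h,\infty)$, the argument of §3.3 gives
$$\|y_+-\chi_+f\|_+\le E_++\eta\|f\|. \tag{15}$$

We first replace $y_+$ by an explicit sum of damped exponentials. Let $w\in\{W,w_0\}$ and $0<\beta<1/2$. Periodize $e^tw(t)$ with period $4+\lceil\log(1/\beta)\rceil$. By the Gevrey bounds, trigonometric interpolation with $O(\log^3(1/\beta))$ terms approximates this periodic function uniformly to within $\beta$.

Multiplication by $e^{-t}$ reduces the later periodic copies to size $O(\beta)$. We obtain a sum of $O(\log^3(1/\beta))$ damped exponentials within $C\beta$ of $w$ in $L^2(0,\infty)$. Dilating gives approximants $\tilde w_j$ with $\|w_j-\tilde w_j\|_+\le C\beta|I_j|^{1/2}$.

Each $z_j$ is a trigonometric polynomial of period $|I_j|$ with $K=O(k\log^2(1/\eta))$ terms. Hence
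$$\|z_j\|_\infty\le\sqrt{K/|I_j|}\,\|z_j\|_{L^2(I_j)}\le C\sqrt{K/|I_j|}\,\mathcal N.$$
Take $\beta=\eta/(CJ\sqrt K)$. Then $v=\sum_{j\ge0}\tilde w_jz_j$ is a sum of $k\log^{O(1)}(k/\eta)$ damped exponentials, with $\|v-y_+\|_+\le\eta\mathcal N$ and $\|v\|_+\le C\mathcal N$.

By Proposition 8 and (15), some $Z$ of cost at most $\kappa=Ck\log^5(k/\eta)$ satisfies
$$\|S_Z^*v\|_+\le E_++3\eta\mathcal N.$$
Proposition 10 needs only $\kappa$, not $Z$. It returns a sum $\tilde f_+$ of $O(k\log^9(k/\eta))$ exponentials with real frequencies, such that
$$\|\tilde f_+-y_+\|\le1.05E_++C\eta\mathcal N.$$
After the reflection $t\mapsto1-t$, the same argument with $\chi_-$ gives $\tilde f_-$.

Output $\tilde f=\tilde f_++\tilde f_-$. Then
$$\|\tilde f-f\|\le\|y-f\|+1.05(E_++E_-)+C\eta\mathcal N\le1.1\big(1+1.05\sqrt2\big)\|g\|+C\eta\mathcal N.$$
Since $1.1(1+1.05\sqrt2)<2.74$, this is at most $3\|g\|+\delta\|f\|$ by the choice of $\eta$. ∎
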